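\documentclass[12pt]{article}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsthm,amsmath,amssymb,enumerate}
\usepackage{natbib}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{col}{Corollary}
\theoremstyle{definition}
\newtheorem{asmp}{Assumption}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\C}{\mathcal C}
\newcommand{\A}{\mathcal A}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Uniqueness of $p$-Energies on the Sierpi\'nski Carpet and Gasket:\\
A Projective Contraction Approach}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the symmetric self-similar $p$-energy on the Sierpi\'nski carpet is unique up to a constant factor, for every $p\in(1,\infty)$. Uniqueness also holds on every planar generalized carpet and on the Sierpi\'nski gasket, where it answers a question left open by Herman, Peirone, and Strichartz in 2004. Earlier uniqueness theorems on these spaces concern quadratic energies. We show that the Radon--Nikodym derivative between the energy measures of two candidates does not depend on the function being measured. This cancellation turns the comparison into a problem about a positive linear operator. We bound the projective diameter of that operator and conclude by contraction in Hilbert's projective metric. The argument uses that the fractal has dimension less than two, and the conclusion fails on the full square.

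\bigskip
\noindent\textbf{Keywords}: Sierpi\'nski Carpet, Sierpi\'nski Gasket, $p$-Energy, Energy Measure, Hilbert's Projective Metric, Birkhoff Contraction.

\noindent\textbf{MSC Codes}: 28A80, 31E05, 46E36, 47H09.
\end{abstract}

\section{Introduction}

Substitutes for the integral $\int|\nabla u|^p$ are needed in many parts of analysis on fractals. For $p=2$, they describe Brownian motion on the Sierpi\'nski gasket and carpet \citep{BP,BB,KZ}. For other exponents, they define Sobolev spaces and $p$-harmonic functions \citep{HPS,CGQ,Kig23,Shi,KS}. On the carpet, they are also tied to the conformal dimension \citep{BK,MS}.

Since no gradient is available, these energies are produced by fixed-point theorems or as limits along subsequences. This raises the question of whether the result depends on the choices made. For $p=2$ it does not: see \citet{Sab} for nested fractals and \citet{BBKT} for carpets. For $p\ne2$, uniqueness was left open on the gasket by \citet{HPS}. To our knowledge it has remained open there and on the carpet, where existence for all $p$ is due to \citet{MS}.

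This paper proves uniqueness for every $p\in(1,\infty)$ on both spaces. Formally, we consider closed, regular, Markovian energies that are invariant under the symmetries of the fractal and reproduce themselves under its similarities. Two such energies are not assumed to share a domain or a scaling factor. We show that they share both and are proportional.

The plan of the proof resembles the work of \citet{WX} on selection models. They compare two candidate solutions of a nonlinear fixed-point equation through the Radon--Nikodym derivative of one with respect to the other. A common factor cancels in this derivative. What remains is governed by a positive linear operator of finite projective diameter, which contracts Hilbert's metric by Birkhoff's theorem.

We carry out three similar steps for energies. Theorem \ref{thm:diam} bounds the projective diameter. Theorem \ref{thm:rank} and Corollary \ref{col:weight} provide the cancellation: any $p$-energy is obtained from any other by reweighting its energy measures with a single function. Theorem \ref{thm:unique} applies the contraction. The cancellation is immediate in the selection model, but here it is the main difficulty.

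\paragraph{Related Literature}
Hilbert's metric was applied to quadratic forms on fractals by \citet{Metz} and \citet{Sab}. The closest precedent is \citet{BBKT}. They bound the projective diameter of a class of Dirichlet forms, and then subtract a multiple of one form from another without leaving the class. Their theorem covers carpets in all dimensions and does not assume self-similarity. Our last step has the same logic.

Our analysis differs from earlier work in three respects. First, the difference of two convex energies need not be convex, so subtraction is not available for $p\ne2$. The common weight restores it. Second, the common weight rests on a rank-one property of energy measures. For $p=2$, this is the statement that the martingale dimension is one, proved by \citet{Kus} for the gasket and \citet{Hino} for planar carpets. We prove it for all $p$, including the small exponents for which finite-energy functions can be discontinuous. Third, we use no Harnack inequality, heat kernel estimate, or differentiability of the energy.

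Several tools are borrowed. Reflecting a crossing path to build barriers goes back to \citet{BB}; see also \citet{BK}. The covering of planar sets by thin strips is due to \citet{ACP}. The strategy of bounding the rank through absolute continuity of image measures is that of \citet{Hino}, and \citet{EM} derive such absolute continuity from lower semicontinuity. We prove the versions that we need.

\paragraph{Outline}
Section \ref{sec:main} sets up the model and states the results. Section \ref{sec:app} discusses their consequences, and Section \ref{sec:end} concludes. The proofs are in the appendix.

\section{Model and Main Results}\label{sec:main}

Fix $p\in(1,\infty)$ and let $p'=p/(p-1)$. The set $K\subset\R^2$ is the attractor of $N$ similarities $F_i$ of ratio $1/\ell$, of one of the following two kinds.

For the \emph{gasket}, $N=3$, $\ell=2$, and $F_i(x)=(x+q_i)/2$, where $q_1,q_2,q_3$ are the corners of an equilateral triangle of side one. We use the Euclidean distance.

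For a \emph{carpet}, $\ell\ge3$ is an integer, and $F_i(x)=(x+i)/\ell$ for $i$ in a proper subset of $\{0,\dots,\ell-1\}^2$. We use the maximum norm. We require that $K$ be connected, contain the boundary of the unit square, and be invariant under the symmetries of the square. We also exclude diagonal contacts: if two cells of the same level meet in exactly one point, then a third cell of that level shares a side with both. The standard carpet has $\ell=3$ and $N=8$.

In both cases $K$ has diameter one and
\begin{equation}\label{eq:dim}
N<\ell^2 .
\end{equation}
Let $G$ be the symmetry group of the triangle or the square. Let $W_n$ be the set of words of length $n$, and put $F_w=F_{w_1}\circ\dots\circ F_{w_n}$. The set $K_w=F_w(K)$ is a \emph{cell} of level $n$, and its \emph{vertices} are the images of the corners. For $w,z\in W_n$, write $z\sim w$ if $K_z\cap K_w\ne\emptyset$, and let $K_w^*=\bigcup_{z\sim w}K_z$. There are at most nine such $z$, including $w$. Let $\mu$ be the probability measure with $\mu(K_w)=N^{-n}$. We write $[s]_a^b=\min\{\max\{s,a\},b\}$.

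\begin{asmp}[$p$-Energy]\label{as}
The linear space $\F\subset L^p(\mu)$, the function $\E\colon\F\to[0,\infty)$, and the number $\rho>0$ satisfy the following, where $\C=\F\cap C(K)$.
\begin{enumerate}[(i)]
\item $\E^{1/p}$ is a seminorm whose kernel is the space of constants, and $\F$ is a reflexive Banach space under $\|u\|_{L^p}+\E(u)^{1/p}$.
\item $\C$ is dense in $\F$ and in $C(K)$.
\item If $u\in\C$, then $[u]_0^1\in\C$ and $\E([u]_0^1)\le\E(u)$.
\item A continuous $u$ belongs to $\C$ if and only if every $u\circ F_i$ does, and then $\E(u)=\rho\sum_i\E(u\circ F_i)$.
\item If $u\in\C$ and $\sigma\in G$, then $u\circ\sigma\in\C$ and $\E(u\circ\sigma)=\E(u)$.
\end{enumerate}
\end{asmp}

We call such an $\E$ a \emph{$p$-energy}. On the standard carpet, one exists for every $p\in(1,\infty)$ by \citet[Theorem 1.1]{MS}. Our proofs do not use this existence result.

\subsection{A Fixed-Point Characterization of Energies}

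Part (iv) says that $\E$ is a fixed point of the map $\E\mapsto\rho\sum_i\E(\,\cdot\circ F_i)$. It also lets us localize $\E$. For $u\in\C$, the numbers $\rho^n\E(u\circ F_w)$, $w\in W_n$, are the cylinder masses of a measure on infinite words. Its image in $K$ under the coding map is the \emph{energy measure} $\Gamma_u$, which has total mass $\E(u)$.

For a bounded Borel weight $g\ge0$, define
\[
\E_g(u)=\int_K g\,d\Gamma_u,\qquad u\in\C .
\]
We call $\A=\E_g$ \emph{admissible} if $\A(u)=\rho\sum_i\A(u\circ F_i)$ and $\A(u\circ\sigma)=\A(u)$ for all $u\in\C$ and $\sigma\in G$. The map $g\mapsto\E_g$ is linear and positive, although each $\E_g$ is nonlinear in $u$. The weight may vanish on large sets, so an admissible form is not assumed to be nondegenerate.

\paragraph{Hilbert's Projective Metric}
For positive functions $\A,\A'$ on the nonconstant elements of $\C$, let
\[
D(\A,\A')=\log\frac{\sup_u\A'(u)/\A(u)}{\inf_u\A'(u)/\A(u)} .
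\]
This vanishes exactly when $\A$ and $\A'$ are proportional. The same formula defines Hilbert's metric on positive vectors in $\R^2$. We use the Birkhoff--Hopf theorem in the following form \citep[Section 2.1]{LN}. If a linear map sends one cone into another, and the images of nonzero elements lie within distance $\Delta<\infty$ of each other, then the map multiplies Hilbert distances by at most $\tanh(\Delta/4)$.

\subsection{Projective Diameter and Cancellation}

\begin{thm}[Projective Diameter]\label{thm:diam}
There is $\Delta<\infty$, depending only on $p$, with the following properties.
\begin{enumerate}[(i)]
\item Any two $p$-energies $\E,\E'$ on $K$ have the same domain and the same scaling factor, and $D(\E,\E')\le\Delta$.
\item Every nonzero admissible form is positive on nonconstant functions. Any two such forms satisfy $D(\E_g,\E_{g'})\le\Delta$.
\end{enumerate}
\end{thm}
\begin{proof}
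See Appendix \ref{app:diam}.
\end{proof}

To use part (ii), we must show that a second energy has the form $\E_g$. Given $u,v\in\C$, let $\nu=\Gamma_u+\Gamma_v+\mu$. For $\nu$-almost every $x$, the formula
\[
\|(a,b)\|_x=\Big(\frac{d\Gamma_{au+bv}}{d\nu}(x)\Big)^{1/p}
\]
defines a seminorm on $\R^2$ (Appendix \ref{app:measures}). In a Euclidean domain, it would be a multiple of $|a\nabla u(x)+b\nabla v(x)|$.

\begin{thm}[Rank One]\label{thm:rank}
For all $u,v\in\C$, the seminorm $\|\cdot\|_x$ has a nonzero kernel for $\nu$-almost every $x$.
\end{thm}
\begin{proof}
See Appendix \ref{app:rank}.
\end{proof}

Any two norms on a line are proportional. The dependence on $u$ therefore cancels when we divide one energy measure by another.

\begin{col}[Common Weight]\label{col:weight}
Let $\E,\E'$ be $p$-energies with energy measures $\Gamma,\Gamma'$. Let $\alpha$ and $\beta$ be the infimum and supremum of $\E'/\E$ over nonconstant elements of $\C$. There is a Borel function $g_0\colon K\to[\alpha,\beta]$ such that $\Gamma'_u=g_0\Gamma_u$ for every $u\in\C$.
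\end{col}
\begin{proof}
See Appendix \ref{app:unique}.
\end{proof}

\subsection{Projective Contraction}

\begin{thm}[Uniqueness]\label{thm:unique}
Let $K$ be a carpet or the gasket, and let $1<p<\infty$. If $(\E,\F,\rho)$ and $(\E',\F',\rho')$ satisfy Assumption \ref{as}, then $\F'=\F$, $\rho'=\rho$, and $\E'=c\,\E$ for a constant $c>0$.
\end{thm}
\begin{proof}
See Appendix \ref{app:unique}.
\end{proof}

The two energies are the images of the weights $1$ and $g_0$ under the linear map $g\mapsto\E_g$. Birkhoff's theorem then gives
\[
D(\E,\E')\le\tanh(\Delta/4)\,D(\E,\E'),
\]
which forces the distance to be zero.

\paragraph{Interpreting the Dimension Condition.}
Condition \eqref{eq:dim} enters only once. If two functions had independent gradients, they would define two transversal flows through $K$. Transversality limits the total flux through the $N^k$ subcells of a typical cell to order $N^{k/2}$. But a flow that crosses the cell must visit about $\ell^k$ subcells. These estimates conflict when $N<\ell^2$.

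The condition cannot be dropped. On the full square, where $N=\ell^2$, the functional $\int\|\nabla u\|^p\,dx$ on $W^{1,p}$ satisfies Assumption \ref{as} for every $G$-invariant norm on $\R^2$.

\subsection{Special Cases}

On the gasket, the problem is usually posed in terms of three boundary values. An \emph{eigenform} is a permutation-invariant function $E_0$ on $\R^3$ with three properties. Its $p$th root is a seminorm whose kernel is the constants. It does not increase under truncation to $[0,1]$. Finally, for some $\rho>0$,
\[
E_0(c)=\rho\,\min\sum_{i=1}^3E_0(c^i)\qquad\text{for all }c\in\R^3,
\]
where the minimum is over extensions of $c$ from the corners to the three midpoints, and $c^i$ lists the values at the vertices of $K_i$. \citet{HPS} proved existence and left uniqueness open.

\begin{col}[Eigenforms]\label{col:eigen}
For every $p\in(1,\infty)$, any two eigenforms on the gasket are proportional.
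\end{col}
\begin{proof}
See Appendix \ref{app:unique}.
\end{proof}

\section{Discussion of Applications}\label{sec:app}

Theorem \ref{thm:unique} shows that the energy of \citet{MS} does not depend, up to normalization, on the subsequences chosen in its construction. It agrees with the output of every other construction that satisfies Assumption \ref{as}. Consequently, $p$-harmonic functions and normalized energy measures are determined by $K$ and $p$ alone.

Properties can also be transferred between constructions. If one $p$-energy on $K$ is uniformly convex or differentiable, then all are. For $p=2$ we did not assume the parallelogram law. Hence, when a Dirichlet form satisfies Assumption \ref{as}, every $2$-energy on $K$ is quadratic.

\section{Conclusion}\label{sec:end}

Symmetry and self-similarity determine the $p$-energy of a planar carpet or the gasket up to scale. The proof reduces the comparison of two nonlinear energies to a positive linear operator on weights, which contracts Hilbert's metric. We have not treated carpets in higher dimensions or energies without symmetry. Nor do we claim that the discrete approximating energies converge along the full sequence.

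\appendix
\numberwithin{equation}{section}
\section{Omitted Proofs}

\subsection{Energy Measures}\label{app:measures}

A connected self-similar set is path connected \citep[Section 1.6]{Kig01}. Hence $K$ is locally path connected, and the components of its open subsets are open and path connected.

By Assumption \ref{as}(iii) and scaling, $\C$ is closed under maxima, minima, and composition with piecewise affine functions on $\R$. Piecewise affine functions are always continuous and have finitely many pieces. By Assumption \ref{as}(iv), applied at a fine level, a function that agrees near each point with some element of $\C$ belongs to $\C$.

\begin{lem}\label{lem:basic}
Let $g\ge0$ be bounded and Borel.
\begin{enumerate}[(i)]
\item $\E_g^{1/p}$ is a seminorm on $\C$, and for $w\in W_n$,
\[
\rho^n\E(u\circ F_w)\le\Gamma_u(K_w)\le\rho^n\sum_{z\sim w}\E(u\circ F_z).
\]
\item Suppose $u_n\in\C$, $\sup_n\E(u_n)<\infty$, and $u_n\to u\in C(K)$ in $L^p$. Then $u\in\C$, $u_n\to u$ weakly in $\F$, and $\E_g(u)\le\liminf_n\E_g(u_n)$.
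\item $\Gamma_u(\{u=a\})=0$ for $u\in\C$ and $a\in\R$. If $u,v\in\C$ and $u-v$ is constant on a Borel set, then $\Gamma_u=\Gamma_v$ on that set.
\item If $b\in\C$, $b\ge0$, and $O$ is a union of components of $\{b>0\}$, then $b\one_O\in\C$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The bounds follow from the definition of $\Gamma_u$. On the space of infinite words, the triangle inequality for weights depending on finitely many letters is Minkowski's inequality. It extends to all weights by approximation in $L^1$ of the sum of the three measures involved.

(ii) The sequence is bounded in the reflexive space $\F$, and every weak cluster point equals $u$. The seminorm $\E_g^{1/p}$ extends continuously to $\F$, so it is weakly lower semicontinuous.

(iii) Let $f_\varepsilon=[u-a]_{-\varepsilon}^{\varepsilon}$. Then $\E(f_\varepsilon)\le\E(u)$, and $u-f_\varepsilon$ is constant on a neighborhood of $B=\{u=a\}$. By (i), $\Gamma_{u-f_\varepsilon}(B)=0$. Apply (ii) with $g=\one_B$ as $\varepsilon\to0$. The second claim follows from the triangle inequality.

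(iv) The function $(b-\varepsilon)_+\one_O$ agrees near each point with $(b-\varepsilon)_+$ or with $0$, so it lies in $\C$. By (iii), its energy is at most $\E(b)$. Apply (ii).
\end{proof}

Part (iii) has a consequence that we use often. Let $f,u_1,\dots,u_r\in\C$. Suppose $K$ is a finite union of Borel sets, on each of which $f-cu_j$ is constant for some $j$ and some $|c|\le1$. Then
\begin{equation}\label{eq:select}
\Gamma_f\le\Gamma_{u_1}+\dots+\Gamma_{u_r}.
\end{equation}

Next, let $\nu$ be a finite measure on $K$, and let $d\Gamma_f/d\nu$ denote the density of the absolutely continuous part. Take refining finite partitions that generate the Borel sets, and let $P_j(x)$ be the atom containing $x$. The density is the almost everywhere limit of $\Gamma_f(P_j(x))/\nu(P_j(x))$. Hence $f\mapsto(d\Gamma_f/d\nu)^{1/p}$ is absolutely homogeneous and subadditive almost everywhere.

For $f=au+bv$ and $\nu\ge\Gamma_u+\Gamma_v$, the $p$th roots of these ratios are seminorms in $(a,b)$, bounded by $|a|+|b|$. Their convergence on $\mathbb Q^2$ implies convergence on $\R^2$. This defines $\|\cdot\|_x$.

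\subsection{Proof of Theorem \ref{thm:diam}}\label{app:diam}

In this subsection, $C$ denotes constants depending only on $p$. On a carpet, a \emph{cutoff} is a function $\psi\in\C$ equal to $0$ on the left side and $1$ on the right side. On the gasket, it is a function $\psi\in\C$ equal to $1$ at $q_1$ and $0$ at $q_2,q_3$. Cutoffs exist by Assumption \ref{as}(ii)--(iii). For admissible $\A$, let $\capa(\A)$ be the infimum of $\A(\psi)$ over all cutoffs.

\begin{lem}[Interpolation]\label{lem:interp}
Let $\psi$ be a cutoff. Let $c$ be a function on the vertices of level $n$, with oscillation $\osc_wc$ on the vertices of $K_w$. There is $f\in\C$ with the following properties for every $w\in W_n$. On $K_w$, it differs from each vertex value by at most $C\osc_wc$. For every admissible $\A$,
\[
\A(f\circ F_w)\le C\,\A(\psi)(\osc_wc)^p .
\]
\end{lem}

\begin{proof}
By \eqref{eq:select}, we may truncate $\psi$ to $[0,1]$. On the gasket, let $\psi_i$ be a symmetric copy of $\psi$ that equals $1$ at $q_i$. Set $f\circ F_w=c_1+\sum_{i=2}^3(c_i-c_1)\psi_i$, where $c_i=c(F_wq_i)$.

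On a carpet, average $\psi$ with its reflection so that $\psi(s,0)=\psi(s,1)$. This does not increase $\A(\psi)$. Put $\psi_1=\psi$ and $\psi_0=1-\psi$. With $c_{ij}=c(F_w(i,j))$, set
\[
f\circ F_w(s,t)=c_{00}+\sum_{i,j\in\{0,1\}}(c_{ij}-c_{00})\min\{\psi_i(s,t),\psi_j(t,s)\}.
\]
On the side $s=i$, this equals $c_{i0}(1-\psi(t,0))+c_{i1}\psi(t,0)$. The analogous formula holds on the horizontal sides. Thus the definitions on neighboring cells agree.

In both cases $f\in\C$ by Assumption \ref{as}(iv). The bounds follow from \eqref{eq:select} and the triangle inequality.
\end{proof}

Interpolating the first coordinate function gives $f_n\in\C$ that converge uniformly to it, with $\E(f_n)\le C\E(\psi)(N\rho\ell^{-p})^n$. The cutoff may depend on $n$. By Lemma \ref{lem:basic}(ii), these energies cannot tend to zero. Therefore
\begin{equation}\label{eq:cap}
\capa(\E)>0,\qquad N\rho\ge\ell^p>1 .
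\end{equation}

\begin{lem}[Barriers]\label{lem:barrier}
Let $\A$ be admissible and $u\in\C$. Suppose the numbers $t_w>0$, $w\in W_n$, satisfy
\[
t_w^p\capa(\A)>8\sum_{z\sim w}\A(u\circ F_z).
\]
There are nonempty compact intervals $J_w\subset u(K_w^*)$ such that:
\begin{enumerate}[(i)]
\item $|J_w|\le Ct_w$;
\item $J_w\cap J_z\ne\emptyset$ whenever $z\sim w$;
\item every path in $K$ from $K_w$ to $K\setminus K_w^*$ contains a point at which $u\in J_w$.
\end{enumerate}
\end{lem}

\begin{proof}
On the gasket, let $J_w$ be the convex hull of the three vertex values. One of the extreme values differs from the middle value by at least $|J_w|/2$. If $|J_w|>0$, truncation at the middle value, followed by an affine change and a symmetry, turns $u\circ F_w$ into a cutoff. Hence $(|J_w|/2)^p\capa(\A)\le\A(u\circ F_w)$, which gives (i). Parts (ii) and (iii) hold because cells meet only at vertices.

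Now let $K$ be a carpet.

\emph{Step 1: A crossing with small oscillation.}
Suppose $u_1,\dots,u_r\in\C$, $t>0$, and $\sum_j\A(u_j)<t^p\capa(\A)$. We claim that some path in $K$ joins the left and right sides while each $u_j$ oscillates on it by at most $4t$.

For $a\in(t\mathbb Z)^r$, put
\[
b_a=\big[\,2t-\max_j|u_j-a_j|\,\big]_0^t .
\]
Only finitely many $b_a$ are nonzero. Let $O_a$ be the union of the components of $\{b_a>0\}$ that meet the left side. The function $b=\max_ab_a\one_{O_a}$ belongs to $\C$ and equals $t$ on the left side. By \eqref{eq:select}, $\A(b)\le\sum_j\A(u_j)$.

If no $O_a$ met the right side, then $1-b/t$ would be a cutoff with energy below $\capa(\A)$. Hence a component of some $\{b_a>0\}$ meets both sides, and it contains the required path.

\emph{Step 2: Symmetrization.}
Apply Step 1 with $t=t_w$ to the functions $u\circ F_z\circ\sigma$, where $z\sim w$ and $\sigma\in G$. Let $Y_w$ be the union of the eight images of the resulting path under $G$. In a rectangle, every left--right path meets every bottom--top path. Hence $Y_w$ is connected, and each $u\circ F_z$ with $z\sim w$ oscillates on it by at most $12t_w$.

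If the cells $z,z'$ share a side, then $F_z(Y_w)$ and $F_{z'}(Y_w)$ are mirror images in that side, and both meet it. They therefore intersect. Since there are no diagonal contacts,
\[
X_w=\bigcup_{z\sim w}F_z(Y_w)
\]
is connected, and $u$ oscillates on it by at most $60t_w$. Let $J_w=u(X_w)$. This gives (i). If $z\sim w$, then $F_z(Y_w)$ meets $F_z(Y_z)$, which gives (ii).

\emph{Step 3: Separation.}
Rescale so that the square of $K_w$ is $[0,1]^2$, and consider the periodic set $P=Y_w+\mathbb Z^2$. By reflection symmetry, its intersection with each closed grid square is the copy of $Y_w$ in that square. It also contains a path along the length of each row and each column of the block $[-1,2]^2$.

A path as in (iii) reaches the boundary of this block. Stop it at the first such time. Up to that time it stays in $K_w^*$, and it crosses one of the four outer rows or columns from one long side to the other. It therefore meets $P$, at a point of $K_w^*\cap P=X_w$.
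\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:diam}]
Take two $p$-energies $\E,\E'$, possibly equal. Let $\A'$ be admissible for $\E'$, with $\capa(\A')>0$. Fix $u\in\C'=\F'\cap C(K)$, a cutoff $\psi\in\C$, and $\varepsilon>0$. Apply Lemma \ref{lem:barrier} to $\A'$ with
\[
t_w^p=\frac{9}{\capa(\A')}\sum_{z\sim w}\A'(u\circ F_z)+\varepsilon(N\rho')^{-n}.
\]
At each vertex of level $n$, choose a cell $w$ containing it and a value $c\in J_w$. By parts (i) and (ii) of the lemma,
\[
\sum_{w\in W_n}(\osc_wc)^p\le C\sum_{w\in W_n}t_w^p
\le C(\rho')^{-n}\Big(\frac{\A'(u)}{\capa(\A')}+\varepsilon\Big).
\]
Let $u_n\in\C$ interpolate these values as in Lemma \ref{lem:interp}. Since $J_w\subset u(K_w^*)$, we have $u_n\to u$ uniformly. Every form $\A$ admissible for $\E$, including $\E$ itself, satisfies
\begin{equation}\label{eq:approx}
\A(u_n)\le C\Big(\frac{\rho}{\rho'}\Big)^n\A(\psi)\Big(\frac{\A'(u)}{\capa(\A')}+\varepsilon\Big).
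\end{equation}

First take $\A=\E$ and $\A'=\E'$, as \eqref{eq:cap} permits. If $\rho<\rho'$, Lemma \ref{lem:basic}(ii) shows that every $u\in\C'$ has $\E(u)=0$. This contradicts the density of $\C'$ in $C(K)$. By symmetry, $\rho=\rho'$.

Now $\E(u_n)$ is bounded in \eqref{eq:approx}, so $u\in\C$. By symmetry, $\C=\C'$. Apply Lemma \ref{lem:basic}(ii), let $\varepsilon\to0$, and optimize over $\psi$. This gives
\begin{equation}\label{eq:compare}
\A(u)\le C\,\frac{\capa(\A)}{\capa(\A')}\,\A'(u),\qquad u\in\C .
\end{equation}
Using \eqref{eq:compare} in both directions gives $D(\E,\E')\le2\log C$. The two norms on $\C$ are equivalent, so their completions $\F,\F'\subset L^p$ coincide.

Finally, \eqref{eq:compare} with $\A'=\E$ shows that every nonzero admissible form has positive capacity. Thus \eqref{eq:compare} applies in both directions to any two such forms, one of which may be $\E$. This proves (ii) with $\Delta=2\log C$.
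\end{proof}

\subsection{Proof of Theorem \ref{thm:rank}}\label{app:rank}

A function can leave the interval $J_w$ inside $K_w$. The next lemma shows that it spends little energy doing so.

\begin{lem}[Flattening]\label{lem:flat}
Let $u\in\C$. At each level $n$, take intervals as in Lemma \ref{lem:barrier}, and let
\[
E_n(u)=\bigcup_{w\in W_n}\{x\in K_w:u(x)\notin J_w\}.
\]
Then $\Gamma_u(E_n(u))\to0$.
\end{lem}

\begin{proof}
Let $s_w=\max J_w$, and let $O_w$ be the union of the components of $\{u>s_w\}$ that meet $K_w$. By Lemma \ref{lem:barrier}(iii), $O_w\subset K_w^*$. Hence
\[
e_n=\max_{w\in W_n}(u-s_w)_+\one_{O_w}
\]
belongs to $\C$ and tends to zero uniformly. The function $u-e_n$ equals $u$ on $\{e_n=0\}$ and takes finitely many values elsewhere. By Lemma \ref{lem:basic}(iii),
\[
\E(u-e_n)=\E(u)-\Gamma_u(\{e_n>0\}).
\]
Lower semicontinuity gives $\Gamma_u(\{e_n>0\})\to0$. This set contains every $x\in K_w$ with $u(x)>s_w$. Apply the same argument to $-u$.
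\end{proof}

A \emph{horizontal strip system} of width $h=r\eta$ is a set
\[
S=\bigcup_{j=1}^r\{(a,b)\in\R^2:\theta_j(a)\le b\le\theta_j(a)+\eta\},
\]
where the $\theta_j$ are piecewise affine and $1$-Lipschitz, and $\theta_{j+1}\ge\theta_j+\eta$. Vertical systems are defined by exchanging the coordinates. The following covering argument is from \citet{ACP}.

\begin{lem}[Strips]\label{lem:strips}
A finite union of axis-parallel squares with sides $\tau_z>0$ is covered by one horizontal and one vertical strip system, each of width at most $C(\sum_z\tau_z^2)^{1/2}$. Here $C$ is absolute.
\end{lem}

\begin{proof}
Let $\delta=\min_z\tau_z$. Cover the union by $M\le C\delta^{-2}\sum_z\tau_z^2$ grid squares of side $\delta$. Order their centers by $(a,b)\preceq(a',b')$ if $a'-a\ge|b'-b|$.

Remove chains with at least $\sqrt M$ elements for as long as possible. This happens at most $\sqrt M$ times. The remaining points split into at most $\sqrt M$ antichains, according to the length of the longest chain ending at each point. A chain lies on the graph of a piecewise affine $1$-Lipschitz function of $a$. An antichain lies on the graph of such a function of $b$. Strips of thickness $\eta=2\delta$ around these graphs cover the grid squares.

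It remains to separate the strips in each family. Sort their lower edges pointwise as $\theta^\circ_1\le\dots\le\theta^\circ_r$. Put $\theta_1=\theta_1^\circ$ and $\theta_j=\max\{\theta_j^\circ,\theta_{j-1}+\eta\}$. These functions are piecewise affine and $1$-Lipschitz. By induction, the first $j$ new strips cover $[\theta_j^\circ,\theta_j+\eta]$ in each fiber. They therefore cover the old strips, and their total width is at most $2\delta\sqrt M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
Suppose the conclusion fails. Then there are $\kappa>0$ and a compact set $A$ with $\nu(A)>0$ such that
\begin{equation}\label{eq:nondeg}
\|(a,b)\|_x\ge\kappa\max\{|a|,|b|\}\qquad\text{for all }x\in A,\ (a,b)\in\R^2 .
\end{equation}
Write $U=(u,v)\colon K\to\R^2$, and fix a cutoff for use in Lemma \ref{lem:interp}. We will choose a large integer $k$, then a small $\varepsilon>0$, and then a large level $n$. The constants $C$ may now depend on $K,p,\E,u,v,A,\kappa$, and the cutoff. They do not depend on $k$, $\varepsilon$, $n$, or the cell under consideration.

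\emph{Step 1: Partial derivatives.}
The map $Q(f)=\kappa^{-1}\one_A(d\Gamma_f/d\nu)^{1/p}$ is sublinear from $\C$ to $L^p(\nu)$. By \eqref{eq:nondeg}, the linear maps
\[
\partial_1(au+bv)=a\one_A,\qquad\partial_2(au+bv)=b\one_A
\]
are well defined and dominated by $Q$.

The Hahn--Banach--Kantorovich theorem states that a linear map from a subspace into an order complete vector lattice, dominated by a sublinear map, has a dominated linear extension \citep[Chapter 1]{AB}. We obtain linear maps $\partial_i\colon\C\to L^p(\nu)$ with $|\partial_if|\le Q(f)$. By H\"older's inequality, for every Borel set $B$,
\begin{equation}\label{eq:holder}
\int_B|\partial_if|\,d\nu\le\kappa^{-1}\Gamma_f(B)^{1/p}\nu(B)^{1/p'} .
\end{equation}
In particular, $L_i(f)=\int\partial_if\,d\nu$ extends to a bounded linear functional on $\F$. By Lemma \ref{lem:basic}(iii), $\partial_if=\partial_if'$ almost everywhere on any Borel set where $f-f'$ is constant.

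\emph{Step 2: Testing with strips.}
For a horizontal strip system $S$ of width $h$, put
\[
H=\sum_j\big[v-\theta_j\circ u\big]_0^\eta\in\C .
\]
Then $0\le H\le h$. On the preimage under $U$ of the $j$th strip, $H$ differs from $v-\theta_j\circ u$ by a constant. Outside $U^{-1}(S)$, it takes finitely many values. Also, $\partial_2(\theta_j\circ u)=0$, because $\theta_j$ is piecewise affine. Hence
\[
\Gamma_H\le2^{p-1}\nu,\qquad\partial_2H=\one_{A\cap U^{-1}(S)} .
\]
Let $\chi\in\C$ satisfy $0\le\chi\le1$, and set $f=\min\{H,h\chi\}$. On $\{H\le h\chi\}$, which contains $\{\chi=1\}$, we have $\partial_2f=\partial_2H\ge0$. Elsewhere, $\partial_2f=h\,\partial_2\chi$. With $i=2$, it follows that
\begin{equation}\label{eq:test}
\nu\big(A\cap U^{-1}(S)\cap\{\chi=1\}\big)\le L_i(f)+h\int|\partial_i\chi|\,d\nu .
\end{equation}
Moreover, $f$ vanishes wherever $\chi$ does, and
\begin{equation}\label{eq:size}
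\|f\|_\infty\le h,\qquad\E(f)\le2^{p-1}\nu(\{\chi>0\})+h^p\E(\chi).
\end{equation}
For vertical systems, the same statements hold with $i=1$.

\emph{Step 3: Choosing a cell.}
For $w\in W_n$, define
\[
B_r(w)=\{x\in K:\dist(x,K_w)\le r\ell^{-n}\},\quad m_w=\nu(B_7(w)),\quad t_w=(\rho^{-n}m_w)^{1/p}.
\]
Each set $B_7(w)$ meets a bounded number of the others, so $\sum_wm_w\le C$. Let $\Lambda\ge1$ be a constant, depending on $k$, that is specified in Step 4. Let $\delta_w$ be the supremum of $|L_1(f)|+|L_2(f)|$ over all $f\in\C$ satisfying
\begin{equation}\label{eq:class}
f=0\text{ outside }B_7(w),\qquad\|f\|_\infty\le\Lambda t_w,\qquad\E(f)\le\Lambda m_w .
\end{equation}

We claim that $\sum_{w\in W_n}\delta_w\to0$. Choose any $f_w$ satisfying \eqref{eq:class}, and let $f^{(n)}=\sum_{w\in W_n}f_w$. Split $W_n$ into a bounded number of classes, within each of which the sets $B_7(w)$ are disjoint. Lemma \ref{lem:basic}(iii) and the triangle inequality give $\E(f^{(n)})\le C\Lambda$. By \eqref{eq:cap},
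\[
\|f^{(n)}\|_{L^p}^p\le C\Lambda^pN^{-n}\sum_wt_w^p\le C\Lambda^p(N\rho)^{-n}\to0 .
\]
Thus $f^{(n)}\to0$ weakly in $\F$, and $\sum_wL_i(f_w)\to0$ for $i=1,2$. The functions $f_w$ and their signs were arbitrary, so the claim follows.

At each level $j$, apply Lemma \ref{lem:barrier} with $\A=\E$ to $u$ and to $v$. By Lemma \ref{lem:basic}(i) and \eqref{eq:cap}, we obtain intervals with
\begin{equation}\label{eq:length}
|J_z^u|,\ |J_z^v|\le C\big(\rho^{-j}\nu(K_z^*)\big)^{1/p},\qquad z\in W_j .
\end{equation}
The right side is positive because $\nu\ge\mu$. Define the exceptional set and the local error by
\[
X=(K\setminus A)\cup E_n(u)\cup E_{n+k}(u)\cup E_{n+k}(v),\qquad
e_w=\delta_w+\nu(X\cap B_7(w)).
\]

On $A$, both $\Gamma_u$ and $\Gamma_v$ dominate $\kappa^p\nu$. Hence $\nu(X\cap A)\to0$ by Lemma \ref{lem:flat}. If $K_w$ meets $A$, then $B_7(w)$ lies within distance $8\ell^{-n}$ of $A$. These neighborhoods decrease to the compact set $A$. Summing only over the cells that meet $A$, we therefore have
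\[
\sum e_w\to0,\qquad\sum\nu(K_w)\ge\nu(A),\qquad\sum m_w\le C .
\]
Put $c_0=\nu(A)/(2C)$, which does not depend on $k$ or $\varepsilon$. For large $n$, the sum of $\nu(K_w)-c_0m_w-e_w/\varepsilon$ is positive. Some cell therefore satisfies
\begin{equation}\label{eq:good}
\nu(K_w)\ge c_0m_w,\qquad e_w\le\varepsilon m_w .
\end{equation}
Fix this cell. Write $m=m_w$, $t=t_w$, $B_r=B_r(w)$, and $d(x)=\ell^n\dist(x,K_w)$. For $z\in W_{n+k}$, put
\[
\gamma_z=\frac{\nu(K_z)}{m},\qquad\gamma_z^*=\frac{\nu(K_z^*)}{m},\qquad\phi_z=\rho^{k/p}\gamma_z^{1/p'} .
\]
The number $\phi_z$ plays the role of the flux through $K_z$.

\emph{Step 4: Two localizing functions.}
Let $\chi$ be the level-$n$ interpolation of $[6-d]_0^1$, truncated to $[0,1]$. It equals $1$ on $B_4$, vanishes outside $B_7$, and has energy at most $C\rho^n$. By \eqref{eq:holder},
\begin{equation}\label{eq:coarse}
\int|\partial_i\chi|\,d\nu\le C\rho^{n/p}m^{1/p'}=Cm/t .
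\end{equation}

Let $\chi_k$ be the level-$(n+k)$ interpolation of $[2-d]_0^1$, truncated to $[0,1]$. It equals $1$ on $K_w$, and vanishes outside the union of the level-$(n+k)$ cells contained in $B_3$. The vertex values oscillate by at most $\ell^{-k}$ on each cell. Hence $\Gamma_{\chi_k}(K_z)\le C\rho^{n+k}\ell^{-kp}$. Applying \eqref{eq:holder} cell by cell gives
\begin{equation}\label{eq:fine}
\int|\partial_1\chi_k|\,d\nu\le C\,\frac mt\,\ell^{-k}\sum_{K_z\subset B_3}\phi_z .
\end{equation}

Let $\mathcal Z$ be any collection of level-$(n+k)$ cells contained in $B_4$. There are at most $CN^k$ such cells, and each has $\gamma_z\le\gamma_z^*\le1$. By \eqref{eq:length} and Lemma \ref{lem:strips}, the rectangles $J_z^u\times J_z^v$, $z\in\mathcal Z$, are covered by two strip systems of width at most
\begin{equation}\label{eq:width}
Ct\rho^{-k/p}\Big(\sum_{z\in\mathcal Z}(\gamma_z^*)^{2/p}\Big)^{1/2}.
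\end{equation}
Also, $J_w^u\times\R$ lies in a single vertical strip of width $Ct$.

All these widths are at most $C_kt$, and $\E(\chi),\E(\chi_k)\le C_k\rho^n$, where $C_k$ is independent of $n$, $w$, and $\Lambda$. Since $t^p\rho^n=m$, \eqref{eq:size} allows us to fix $\Lambda$ in advance, depending on $k$, so that all the associated test functions satisfy \eqref{eq:class}.

Apply \eqref{eq:test} to the single strip and $\chi_k$. Every point of $K_w\setminus X$ is counted on its left side. By \eqref{eq:good} and \eqref{eq:fine},
\begin{equation}\label{eq:lower}
c_0\le\varepsilon+C\ell^{-k}\sum_{K_z\subset B_3}\phi_z .
\end{equation}
Next apply \eqref{eq:test} to the two systems associated with $\mathcal Z$, using $\chi$. Every point of $\bigcup_{z\in\mathcal Z}K_z\setminus X$ is counted, and each point lies in at most four cells. By \eqref{eq:good}, \eqref{eq:coarse}, and \eqref{eq:width},
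\begin{equation}\label{eq:area}
\sum_{z\in\mathcal Z}\gamma_z\le C_1\varepsilon+C_1\rho^{-k/p}\Big(\sum_{z\in\mathcal Z}(\gamma_z^*)^{2/p}\Big)^{1/2},
\end{equation}
where $C_1$ is independent of $k$ and $\varepsilon$.

\emph{Step 5: Bounding the total flux.}
Call a cell $K_z\subset B_4$ of level $n+k$ \emph{regular} if $\gamma_z^*\le18^{p'}\gamma_z$. For $s\in\{1,2^{-1},2^{-2},\dots\}$, let $r_s$ be the number of regular cells with $s/2<\gamma_z\le s$. Put $T_s=\rho^{k/p}s^{1/p'}$.

If $s\ge4C_1\varepsilon$ and $r_s\ge1$, then \eqref{eq:area} for these cells gives
\[
\frac{r_ss}{2}\le\frac{r_ss}{4}+C\rho^{-k/p}r_s^{1/2}s^{1/p}.
\]
Thus $r_s\le CT_s^{-2}$. We also have $r_s\le CN^k$. The sum of $\phi_z$ over this class is therefore at most
\[
r_sT_s\le C\min\{T_s^{-1},N^kT_s\}.
\]
The numbers $T_s$ form a geometric progression of ratio $2^{-1/p'}$, so these bounds sum to at most $CN^{k/2}$.

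The classes with $s<4C_1\varepsilon$ contribute at most $CN^k\rho^{k/p}\varepsilon^{1/p'}$ in total. We take $\varepsilon$ small enough, given $k$, that this is at most one. Then
\begin{equation}\label{eq:regular}
\sum_{z\text{ regular}}\phi_z\le CN^{k/2}.
\end{equation}

If $K_z\subset B_4$ is not regular, then $\gamma_z<18^{-p'}\sum_{z'\sim z}\gamma_{z'}$. Subadditivity of $x\mapsto x^{1/p'}$ gives $\phi_z\le\frac1{18}\sum_{z'\sim z}\phi_{z'}$. For $0\le j\le\ell^k$, let $\Phi_j$ be the sum of $\phi_z$ over the cells contained in $B_{3+j\ell^{-k}}$. Each cell has at most nine neighbors, so \eqref{eq:regular} yields
\[
\Phi_j\le CN^{k/2}+\tfrac12\Phi_{j+1},\qquad0\le j<\ell^k .
\]
Since $\Phi_{\ell^k}\le CN^k\rho^{k/p}$, iteration gives
\[
\Phi_0\le CN^{k/2}+C\,2^{-\ell^k}N^k\rho^{k/p}\le CN^{k/2}.
\]

Substituting in \eqref{eq:lower}, we obtain
\[
c_0\le\varepsilon+C\big(N/\ell^2\big)^{k/2}.
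\]
The constants $c_0>0$ and $C$ do not depend on $k$ or $\varepsilon$. By \eqref{eq:dim}, this inequality fails when $k$ is large and $\varepsilon$ is then small. This contradiction proves the theorem.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:unique} and the Corollaries}\label{app:unique}

\begin{proof}[Proof of Corollary \ref{col:weight}]
By Theorem \ref{thm:diam}, the domains and scaling factors agree, and $0<\alpha\le\beta<\infty$. Comparing cylinder masses gives
\[
\alpha\Gamma_f\le\Gamma'_f\le\beta\Gamma_f,\qquad f\in\C .
\]
For $u,v\in\C$, form the seminorms on $\R^2$ associated with $\Gamma$ and $\Gamma'$, using a common dominating measure. They have the same kernel almost everywhere, and that kernel is nonzero by Theorem \ref{thm:rank}. They are therefore proportional. For any finite measure $\lambda$ with $\Gamma_u,\Gamma_v\ll\lambda$, it follows that
\begin{equation}\label{eq:cross}
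\frac{d\Gamma'_u}{d\lambda}\,\frac{d\Gamma_v}{d\lambda}
=\frac{d\Gamma_u}{d\lambda}\,\frac{d\Gamma'_v}{d\lambda}\qquad\lambda\text{-a.e.}
\end{equation}

The reflexive space $\F$ injects continuously into $L^p(\mu)$, so the separable space $L^{p'}(\mu)$ has dense image in $\F^*$. Hence $\F^*$ and $\F$ are separable. Take a sequence $(v_j)$ dense in $\C$ for the norm of $\F$. Choose $a_j>0$ so that
\[
\lambda=\sum_ja_j\Gamma_{v_j},\qquad\lambda'=\sum_ja_j\Gamma'_{v_j}
\]
are finite. If $\lambda(B)=0$, then $\Gamma_u(B)\le\E(u-v_j)$ for every $j$, so $\Gamma_u(B)=0$.

Let $g_0=d\lambda'/d\lambda$, taken with values in $[\alpha,\beta]$. Apply \eqref{eq:cross} with $v=v_j$, multiply by $a_j$, and sum over $j$. The result is $d\Gamma'_u/d\lambda=g_0\,d\Gamma_u/d\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
Theorem \ref{thm:diam} gives $\F'=\F$ and $\rho'=\rho$. Suppose $\alpha<\beta$ in Corollary \ref{col:weight}. For $(a,b)\in\R_+^2$, define
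\[
T(a,b)=a(\E'-\alpha\E)+b(\beta\E-\E').
\]
This equals $\E_g$ for the nonnegative weight $g=a(g_0-\alpha)+b(\beta-g_0)$. As a linear combination of $\E$ and $\E'$, it is symmetric and self-similar, hence admissible. It is nonzero when $(a,b)\ne0$.

By Theorem \ref{thm:diam}(ii), the positive linear map $T$ has projective diameter at most $\Delta$. Moreover,
\[
T(1,1)=(\beta-\alpha)\E,\qquad T(\beta,\alpha)=(\beta-\alpha)\E'.
\]
The Hilbert distance between $(1,1)$ and $(\beta,\alpha)$ is $\log(\beta/\alpha)$. The Birkhoff--Hopf theorem gives
\[
\log\frac\beta\alpha=D(\E,\E')\le\tanh\Big(\frac\Delta4\Big)\log\frac\beta\alpha ,
\]
a contradiction. Thus $\E'=\alpha\E$ on $\C$, and by density on $\F$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{col:eigen}]
Let $E_0$ be an eigenform. Extend $(1,0,0)$ by $\varepsilon$ at the two midpoints adjacent to $q_1$ and by $0$ at the third. This gives $1\le\rho((1-\varepsilon)^p+2\varepsilon^p)$, so $\rho>1$.

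Let $\E_n(u)$ be $\rho^n$ times the sum of $E_0$ over the vertex values of the level-$n$ cells. This sequence is nondecreasing. Put $\E=\lim_n\E_n$ and $\F=\{u\in C(K):\E(u)<\infty\}$. Parts (iii)--(v) of Assumption \ref{as} are immediate.

A function on the vertices with $\E(u)<\infty$ oscillates by at most $C\rho^{-n/p}\E(u)^{1/p}$ on each level-$n$ cell, by summing a geometric series over the finer levels. It therefore extends continuously. This estimate identifies the kernel of $\E$. Together with lower semicontinuity under uniform convergence, it also shows that $\F$ is complete.

Any values on the level-$n$ vertices extend to an element of $\F$ by successive minimization. By truncation, the extension can be kept within the range of the vertex values on each cell. Hence $\F$ is dense in $C(K)$.

Finally, $E_0(c)$ is comparable to $\sum_{i<j}|c_i-c_j|^p$. Replace $E_0$ by this sum in $\E_n$, add $\|u\|_{L^p}^p$, and take a limit along a free ultrafilter. The $p$th root is an equivalent norm on $\F$ that satisfies Clarkson's inequalities. So $\F$ is reflexive, and $\E$ is a $p$-energy.

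Since $E_0(c)$ is the minimum of $\E$ over functions with corner values $c$, the corollary follows from Theorem \ref{thm:unique}.
\end{proof}

\end{document}
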